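\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\BR}{{\mathbb{R}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BD}{{\mathbf{D}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\fw}{{\mathfrak{w}}}
\newcommand{\fv}{{\mathfrak{v}}}
\newcommand{\fk}{{\mathfrak{k}}}
\newcommand{\fh}{{\mathfrak{h}}}
\newcommand{\fx}{{\mathfrak{x}}}
\newcommand{\fr}{{\mathfrak{r}}}
\newcommand{\fu}{{\mathfrak{u}}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}

\begin{document}
\title[Dehn twists, Donaldson invariants and Stein fillings]
{Dehn twist relators, Donaldson invariants and the geography of Stein fillings}
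\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $7\chi+11\sigma$ is bounded below on the Stein fillings of any closed contact $3$-manifold, and we construct a contact manifold with arbitrarily large Stein fillings on which it stays bounded. This determines the best linear lower bound for the signature of a Stein filling in terms of its Euler characteristic. It also proves Stipsicz's finiteness conjecture for fillings with torsion first Chern class. The same method shows that every non-trivial relatively minimal Lefschetz fibration of genus at least two over the sphere has slope greater than one. We treat a coefficient of the Donaldson series as a character on the kernel of a central extension of the mapping class group. Its values are powers of two, and the integrality of Donaldson invariants restricts the exponents.
\end{abstract}

\maketitle
\tableofcontents

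\section{Introduction}\label{sec.intro}

The geography problem for Stein fillings asks which values the Euler characteristic $\chi$ and the signature $\sigma$ can take on the Stein fillings of a fixed contact $3$-manifold $(Y,\xi)$. Stipsicz \cite{St2} proved that $2\chi+3\sigma$ is bounded below on these fillings, and he conjectured that only finitely many pairs $(\chi,\sigma)$ occur. Baykur and Van Horn-Morris \cite{BV} disproved the conjecture. Their fillings are built from powers of a product of ten Dehn twists, and have $\chi\to\infty$ and $\sigma/\chi\to-3/5$. One is thus led to ask for the least number $s$ such that
\[
\sigma+s\chi \ \text{ is bounded below on the Stein fillings of each }(Y,\xi).
\]
The results just mentioned give $3/5\le s\le 2/3$, and we know of no improvement of either bound.

There is a parallel problem for Lefschetz fibrations $f:X\to S^2$ of genus $g\geq2$, which we always take to be relatively minimal. If $f$ has $e>0$ critical points, put $K_f^2=2e+3\sigma(X)$ and $\chi_f=(e+\sigma(X))/4$. The ratio $K_f^2/\chi_f$ is the \emph{slope} of $f$. For holomorphic fibrations it is at least $4-4/g$, by work of Xiao \cite{X} and of Cornalba and Harris \cite{CH}. Hain conjectured the same for all Lefschetz fibrations, and Monden \cite{Mo} found counterexamples. \c{C}engel and Korkmaz \cite{CK} then obtained slopes arbitrarily close to $2$; see \cite{AC} for recent work in this direction. From below, Stipsicz's inequality $K_f^2\geq 4g-4$ \cite{St1} shows that the slope is positive, but does not keep it away from zero.

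In this paper we prove that
\[
s=\frac{7}{11}~,
\]
and that every slope is greater than $1$. Both lower bounds concern the quantity $7\chi+11\sigma$.

Our method comes from the treatment of anomalies in TQFT by Gilmer and Masbaum \cite{GM}. They lift Dehn twists to a central extension of the mapping class group and show that the lift of a relator is determined by two integers, its exponent sum and a signature. The scalar by which a relator acts in a TQFT can then be read off from these two integers. We apply this to Donaldson theory, where the scalar attached to a positive relator is the leading coefficient of the Donaldson series of its Lefschetz fibration. In \cite{GM} the scalars are roots of unity. Here they turn out to be $2^{(7e+11\sigma)/4}$. Since Donaldson invariants of bounded degree have bounded denominators, the exponent cannot be negative. The extremal case is also visible in \cite{GM}. The kernel of their universal central extension is generated by a relator on a one-holed torus with $e=11$ and $\sigma=-7$, and our extremal fillings are made from this relator.

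The power of two is the one predicted by Witten's formula \cite{Wi} relating Donaldson and Seiberg--Witten invariants. The closest earlier work on the leading coefficient is due to Sivek \cite{Si}. He proved that the canonical class of a symplectic $4$-manifold with $b_1=0$ and $b^+>1$ is a Donaldson basic class, and in many situations he determined the basic classes of a Lefschetz fibration which are maximal on the fiber. What we add is the value of the coefficient. The idea that gauge theory should bound $7\chi+11\sigma$ from below on closed manifolds with few basic classes goes back to Fintushel and Stern and to Mari\~no, Moore and Peradze \cite{MMP}. Such bounds have been derived from the $SO(3)$-monopole cobordism, subject to hypotheses on gluing \cite{FKLM,FL}. We use neither these results nor Witten's formula.

The paper is arranged as follows. Section~\ref{sec.rel} describes the central extension and shows that an additive invariant of positive relators is a combination of $e$ and $\sigma$. Section~\ref{sec.don} states the facts from Donaldson theory that we quote. The formula for the leading coefficient is Theorem~\ref{lead} in Section~\ref{sec.lead}, where we also explain how it leads to inequalities. It is proved in Section~\ref{sec.proof} when all fibers are irreducible, and in Section~\ref{sec.red} in general.

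The last three sections contain the applications. The slope inequality is Theorem~\ref{slope}. We do not know whether it is optimal: the infimum of the slopes in genus $g\geq3$ is now known to lie between $1$ and $2$. The bound for Stein fillings is Theorem~\ref{stein}, and Corollary~\ref{finite} deduces that Stipsicz's conjecture holds for fillings with torsion first Chern class. Theorem~\ref{sharp} shows that the bound for Stein fillings is optimal.

\section{Positive relators and a central extension}\label{sec.rel}

Let $\Sigma$ be a closed oriented surface of genus $g\geq3$, with mapping class group $\Gamma_g$. We write $D(\alpha)$ for the right-handed Dehn twist along $\alpha$. A \emph{word} is a finite sequence $\fw=\alpha_1\cdots\alpha_e$ of isotopy classes of homotopically non-trivial simple closed curves. Thus all our words are positive. We put $e(\fw)=e$ and $D(\fw)=D(\alpha_1)\cdots D(\alpha_e)$. We call $\fw$ \emph{non-separating} if all its letters are, and a \emph{relator} if $D(\fw)=1$. A \emph{conjugate} of $\fw$ is obtained by applying one mapping class to all the letters.

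Words are \emph{equivalent}, written $\sim$, if they are related by Hurwitz moves $\alpha\beta\leftrightarrow\beta'\alpha$, where $\beta'=D(\alpha)(\beta)$. Repeating this move gives
\begin{equation}\label{move}
\fw\,\beta\ \sim\ \beta''\,\fw~,\qquad \beta''=D(\fw)(\beta)~.
\end{equation}
In particular, a relator commutes with every word up to equivalence.

A relator $\fw$ determines a Lefschetz fibration $X(\fw)\to S^2$ which depends only on the equivalence class of $\fw$, and every Lefschetz fibration of genus $g$ arises in this way \cite[Chapter 8]{GS}. We denote a regular fiber and its homology class by $F$, and put $\sigma(\fw)=\sigma(X(\fw))$. Products of relators correspond to fiber sums, so $e$ and $\sigma$ are additive. For a compact oriented $4$-manifold $X$ and a relator $\fw$ we set
\[
q(X)=\frac{7\chi(X)+11\sigma(X)}4~,\qquad q(\fw)=\frac{7e(\fw)+11\sigma(\fw)}4~.
\]
As $\chi(X(\fw))=e(\fw)-4(g-1)$, we have
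\begin{equation}\label{qq}
q(X(\fw))=q(\fw)-7(g-1)~.
\end{equation}

\begin{ex}\label{two}
We will need two non-separating relators.

(i) Take a K3 surface whose Picard group is generated by a very ample class of square $2g-2$. All members of a Lefschetz pencil in this class are irreducible. Blowing up the base points gives a relator $\fk$ with
\[
X(\fk)=K3\,\#\,(2g-2)\CPb,\quad e(\fk)=6g+18,\quad \sigma(\fk)=-2g-14,\quad q(\fk)=5g-7.
\]

(ii) The double cover of $\mathbb{CP}^1\times\mathbb{CP}^1$ branched along a generic curve of bidegree $(2g+2,4)$ is the elliptic surface $E(g+1)$. One projection gives the elliptic fibration. The other gives a Lefschetz fibration of genus $g$, whose fiber meets the elliptic fiber twice. It is the fiber sum of two copies of the usual hyperelliptic fibration on a rational surface \cite{GS}. Its relator $\fh$ has
\[
e(\fh)=16g+8,\qquad \sigma(\fh)=-8g-8,\qquad q(\fh)=6g-8.
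\]

Both fibrations have sections, and
\begin{equation}\label{det}
e(\fh)\sigma(\fk)-e(\fk)\sigma(\fh)=16(g-1)(g-2)\neq0~.
\end{equation}
\end{ex}

From now on, $\fv$ denotes the relator $\fk^2$.

\begin{lem}\label{divide}
For every non-separating word $\fw$ there is a non-separating word $\fx$ such that $\fw\fx$ is equivalent to a product of conjugates of $\fv$.
\end{lem}

\begin{proof}
Let $\fw=\alpha_1\cdots\alpha_e$. Since $\Gamma_g$ is transitive on non-separating curves, some conjugate of $\fv$ has the form $\alpha_i\fx_i$. Take $\fx=\fx_e\cdots\fx_1$, and use (\ref{move}) to move the relators $\alpha_e\fx_e,\ \alpha_{e-1}\fx_{e-1},\dots$ out of the middle of $\fw\fx$ one after another.
\end{proof}

\begin{prop}\label{linear}
Let $\nu$ be a real function on non-separating relators which is additive and invariant under equivalence. Then $\nu$ is a linear combination of $e$ and $\sigma$, and it is determined by $\nu(\fk)$ and $\nu(\fh)$.
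\end{prop}

\begin{proof}
The equivalence classes of non-separating words form a monoid, in which the relators form a central submonoid. Let $G$ be the monoid of fractions $\fw/\fr$ obtained by inverting the relators $\fr$. Every letter is invertible in $G$ by Lemma~\ref{divide}, so $G$ is a group. The map $D$ gives a central extension
\[
1\longrightarrow Z\longrightarrow G\longrightarrow\Gamma_g\longrightarrow1~,
\]
where $Z$ consists of the quotients of two relators. The functions $\nu$, $e$ and $\sigma$ extend to homomorphisms $Z\to\BR$.

By (\ref{move}), all letters are conjugate in $G$, so $H_1(G)$ is cyclic. Also $H_2(\Gamma_g;\BQ)\cong\BQ$ for $g\geq3$ (see \cite{KS}). The exact sequence $H_2(\Gamma_g)\to Z\to H_1(G)$ now shows that $Z$ has rank at most two. By (\ref{det}), the relators $\fk$ and $\fh$ form a basis of $Z\otimes\BQ$, and $e$ and $\sigma$ form a basis of $\operatorname{Hom}(Z,\BR)$.
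\end{proof}

\begin{rem}
The letters in $G$ play the part of the lifts $W(\alpha)$ of \cite{GM}. There, a relator lifts to the power $e+\sigma$ of a fixed central element, $\sigma$ being the signature of a linking matrix. Our extension remembers $e$ and $\sigma$ separately. Closely related statements appear in \cite{Ge,EN,Au}.
\end{rem}

\section{The Donaldson series}\label{sec.don}

We identify $H_2$ and $H^2$ of a closed oriented smooth $4$-manifold $X$. Suppose that $X$ is simply connected and that $b^+(X)\geq3$ is odd. Fix a homology orientation, which affects only signs. For $w\in H^2(X;\BZ)$, let $D^w_X$ be the Donaldson invariant, normalized as in \cite{KM}, and let $u$ be the point class. The Donaldson series is
\[
\BD^w_X(h)=\sum_{d\geq0}\frac1{d!}\,D^w_X\bigl((1+\tfrac u2)h^d\bigr)~,\qquad h\in H_2(X;\BR)~.
\]
We call $X$ \emph{standard} if, in addition, it has simple type in the sense of \cite{KM}. We use the following five facts.

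\smallskip\noindent
(D1) \emph{Structure and adjunction} \cite{KM}. If $X$ is standard, then
\[
\BD^w_X(h)=\exp(h^2/2)\sum_x(-1)^{(w^2+w\cdot x)/2}\,a_x\exp(x\cdot h)~.
\]
Here $x$ runs over a finite set of characteristic classes, the \emph{basic classes}. This set is invariant under $x\mapsto-x$, and the \emph{coefficients} $a_x$ are non-zero rational numbers. If $S$ is a connected embedded surface of positive genus with $[S]\neq0$ and $S^2\geq0$, then $2\operatorname{genus}(S)-2\geq S^2+|x\cdot S|$ for every basic class $x$.

\smallskip\noindent
(D2) \emph{Tight surfaces} \cite{KM}. If $X$ contains an embedded surface of genus $2$ and square $2$, then $X$ has simple type.

\smallskip\noindent
(D3) \emph{Elliptic surfaces and blow-ups} \cite{KM,FS1}. For $n\geq2$, the surface $E(n)$ is standard, and $\BD^0_{E(n)}(h)=\pm\exp(h^2/2)\sinh^{n-2}(T\cdot h)$, where $T$ is the elliptic fiber. If $X$ is standard, then so is $X\#\CPb$. Its basic classes are the $x\pm E$, with coefficients $a_x/2$, where $E$ is the exceptional class.

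\smallskip\noindent
(D4) \emph{Rational blowdown} \cite{FS2}. Let $S$ be an embedded sphere of square $-4$ in a standard manifold $X$, with simply connected complement. Let $X'$ be the rational blowdown along $S$, so that $H_2(X';\BR)=S^\perp$. Then $\BD^0_{X'}=\pm(\BD^0_X-\BD^S_X)$ on $S^\perp$. In terms of (D1), the terms with $x\cdot S\equiv2\pmod4$ are doubled and the others disappear.

\smallskip\noindent
(D5) \emph{Integrality} \cite{D1,KM}. There is a power of two $M$, independent of $X$, such that $M^{d+1}D^w_X((1+\frac u2)h^d)\in\BZ$ for all $d\geq0$ and all $h\in H_2(X;\BZ)$.

\smallskip
The last fact is part of the construction of the invariants. Indeed, $D^w_X(z)=\pm D^{w+E}_{X\#\CPb}(Ez)$, and the bundles used on the right carry no flat connections. For $z=h^d$ or $z=uh^d$, one cuts down the moduli space by representatives of at most $d+2$ integral classes of the form $4\mu(\,\cdot\,)$. Up to a fixed normalizing factor, the invariant is the signed number of points that remain, divided by $4$ for each class used.

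\section{The leading coefficient}\label{sec.lead}

\begin{de}\label{adm}
A Lefschetz fibration $X\to S^2$ of genus $g\geq3$ is \emph{admissible} if $X$ is standard and $F$ is a primitive class. A basic class $x$ is \emph{leading} if $x\cdot F=2g-2$. An admissible fibration is \emph{monic} if it has exactly one leading class $x$, and we then put $a(X)=|a_x|$. We apply the same adjectives to relators.
\end{de}

By (D1), all basic classes of an admissible fibration satisfy $|x\cdot F|\le2g-2$. The next lemma provides many admissible fibrations.

\begin{lem}\label{big}
If $\fw$ is any relator and $\fv'$ is a conjugate of $\fv$, then $\fw\fv'$ is admissible.
\end{lem}

\begin{proof}
We may assume $\fv'=\fv$. Put $X=X(\fw\fv)$. Since $X(\fk)$ is simply connected and has a section, the letters of $\fk$ normally generate $\pi_1(\Sigma)$. Hence the complement of a regular fiber in $X$ is simply connected. It follows that $X$ is simply connected. It also follows that the boundary of a normal disk to $F$ bounds in the complement of $F$, so $F$ is primitive.

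Let $\gamma$ be a circle in the base enclosing the critical values of the first copy of $\fk$. The fibration is trivial over $\gamma$. Let $\alpha$ be the first letter of $\fk$, and let $\beta$ be a curve meeting $\alpha$ once. The thimbles of $\alpha$ in the two copies of $\fk$ form a sphere of square $-2$, which meets the square zero torus $\beta\times\gamma$ once. Smoothing the union of this sphere and two parallel copies of the torus gives a surface of genus $2$ and square $2$ which misses a fiber. Its class is positive and orthogonal to the non-zero isotropic class $F$, so $b^+(X)\geq2$. Finally, $b^+(X)$ is odd because $X$ is almost complex, and (D2) applies.
\end{proof}

Here is the formula on which the applications rest.

\begin{thm}\label{lead}
Every admissible Lefschetz fibration $X\to S^2$ is monic, and
\[
a(X)=2^{\,2+q(X)}~.
\]
\end{thm}

We postpone the proof to Sections~\ref{sec.proof} and~\ref{sec.red}, and first draw two consequences.

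\begin{cor}\label{symp}
Let $(X,\omega)$ be a standard symplectic manifold with $[\omega]=h\in H^2(X;\BZ)$ and canonical class $K$. Put $n=K\cdot h$. Then $|x\cdot h|\le n$ for all basic classes $x$. Exactly one of them has $x\cdot h=n$, and its coefficient is $\pm2^{2+q(X)}$.
\end{cor}

\begin{proof}
For suitable large $k$ there is a symplectic Lefschetz pencil on $X$ with fiber class $kh$ \cite{D3}, all of whose members are irreducible \cite{Sm2}. Blow up its $r=k^2h^2$ base points. We obtain an admissible fibration on $\widetilde X=X\#r\CPb$ with $F=kh-\sum E_i$ and $2g-2=kn+r$.

By (D3), the basic classes of $\widetilde X$ are the classes $x+\sum\pm E_i$, with coefficients $2^{-r}a_x$. Their values on $F$ are $k\,x\cdot h+\sum\pm1$. Thus $|x\cdot h|\le n$, and the leading classes of $\widetilde X$ are the $x+\sum E_i$ with $x\cdot h=n$. Since $q(\widetilde X)=q(X)-r$, the result follows from Theorem~\ref{lead}.
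\end{proof}

\begin{cor}\label{bound}
There is an absolute constant $B$ with the following properties.

(i) For every admissible fibration $X\to S^2$ of genus $g$, one has $q(X)\geq-B(2g-1)$.

(ii) In the situation of Corollary~\ref{symp}, one has $q(X)\geq-B(n+1)$.
\end{cor}

\begin{proof}
In case (i), put $h=F$ and $n=2g-2$. In both cases the function
\[
\phi(t)=\exp(-t^2h^2/2)\,\BD^0_X(th)=\sum_xa_x\exp(t\,x\cdot h)
\]
is a linear combination of the $\exp(jt)$ with $j\in\BZ$ and $|j|\le n$. The coefficient of $\exp(nt)$ is $\pm2^{2+q(X)}$. Consider the polynomial $p(y)=\prod_{j=-n}^{n-1}(y-j)$, which has degree $2n$ and integer coefficients. Then
\[
\bigl(p(d/dt)\phi\bigr)(0)=\pm(2n)!\;2^{2+q(X)}~.
\]
All derivatives of $\exp(-t^2h^2/2)$ at $0$ are integers. So (D5) and the Leibniz rule give $M^{d+1}\phi^{(d)}(0)\in\BZ$. Therefore $M^{2n+1}(2n)!\,2^{2+q(X)}$ is an integer. The exponent of $2$ in $(2n)!$ is at most $2n$, and so
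\[
q(X)\geq-2-2n-(2n+1)\log_2M~.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{lead} for irreducible fibers}\label{sec.proof}

A Lefschetz fibration determines, up to homotopy, an almost complex structure for which the fibers are pseudo-holomorphic. Let $K$ be its canonical class. Then $K\cdot F=2g-2$. The following lemma should be compared with the results of \cite{Si}.

\begin{lem}\label{line}
If $X\to S^2$ is admissible and all its fibers are irreducible, then every leading class lies in $K+\BR F$.
\end{lem}

\begin{proof}
Let $\eta$ be a rational class with $\eta\cdot F>0$. For large rational $t$, the class $\eta+tF$ is represented by a symplectic form with canonical class $K$ \cite{Go2}. A positive multiple of this class is represented by a connected symplectic surface $S$ of positive genus \cite{D2}, and $2\operatorname{genus}(S)-2=S^2+K\cdot S$. By (D1), every basic class $x$ satisfies $(K-x)\cdot(\eta+tF)\geq0$. If $x$ is leading, this says that $(K-x)\cdot\eta\geq0$. As this holds whenever $\eta\cdot F>0$, the class $K-x$ vanishes on $F^\perp$.
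\end{proof}

For an admissible fibration and a class $w$ with $w\cdot F=1$, put
\[
L^w_X(h)=\sum_{x\text{ leading}}(-1)^{(w^2+w\cdot x)/2}\,a_x\exp(x\cdot h)~.
\]
Let $X$ be a fiber sum of $X_1$ and $X_2$. Classes $h_i\in H_2(X_i;\BR)$ with $h_1\cdot F=h_2\cdot F$ can be glued to a class $h_1\#h_2$ on $X$ with the same value on $F$. We choose it to depend linearly on $(h_1,h_2)$. The next statement is the part of Mu\~noz's gluing formula which concerns the leading classes.

\begin{thm}[Mu\~noz \cite{Mu}]\label{munoz}
Suppose that $X_1$, $X_2$ and their fiber sum $X$ are admissible, and let $w_i\cdot F=1$ for $i=1,2$. Then there is a class $w$ on $X$ with $w\cdot F=1$ such that
\[
L^w_X(h_1\#h_2)=\pm2^{7g-9}\exp(2h_1\cdot F)\,L^{w_1}_{X_1}(h_1)\,L^{w_2}_{X_2}(h_2)~,
\]
with a sign independent of $h_1$ and $h_2$.
\end{thm}

\begin{lem}\label{sum}
Suppose that $X_1$, $X_2$ and their fiber sum $X$ are admissible.

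(i) If $X$ is monic, then so are $X_1$ and $X_2$, and $a(X)=2^{7g-9}a(X_1)a(X_2)$.

(ii) If $X_1$ and $X_2$ are monic and have irreducible fibers, then $X$ is monic.
\end{lem}

\begin{proof}
Choose $h_i$ with $h_i\cdot F=1$ on which the basic classes of $X_i$ take distinct values. Apply Theorem~\ref{munoz} to $(th_1,th_2)$, and regard both sides as finite sums of real exponentials in $t$.

In case (i), the left side has exactly one term. In a product of two non-zero exponential sums, the largest exponents add, and so do the smallest. Hence both factors on the right have exactly one term. Comparing coefficients gives the formula for $a(X)$.

In case (ii), the right side has exactly one term. By Lemma~\ref{line}, distinct leading classes of $X$ take distinct values on $h_1\#h_2$. So there is exactly one leading class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lead} for non-separating relators]
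The relators $\fk$ and $\fh$ are admissible. By (D3) they are monic, with
\begin{equation}\label{values}
a(X(\fk))=2^{-(2g-2)}~,\qquad a(X(\fh))=2^{-(g-1)}~.
\end{equation}
Lemmas~\ref{big} and~\ref{sum}(ii) show that $\fv$ is monic, and then that every non-empty product of conjugates of $\fv$ is monic.

Let $\fw$ be an admissible non-separating relator, and choose $\fx$ as in Lemma~\ref{divide}. Then $\fx$ is a relator, $\fx\fv$ is admissible, and $\fw(\fx\fv)$ is monic. By Lemma~\ref{sum}(i), $\fw$ is monic. We may therefore put
\[
\nu(\fw)=7g-9+\log_2a(X(\fw))~.
\]
The same lemma gives $\nu(\fw\fw')=\nu(\fw)+\nu(\fw')$ whenever all three relators are admissible.

We extend $\nu$ to all non-separating relators by $\nu(\fw)=\nu(\fw\fv)-\nu(\fv)$. The extension is invariant under equivalence. It is additive because $(\fw\fv)(\fw'\fv)\sim(\fw\fw'\fv)\fv$. From (\ref{values}) we find
\[
\nu(\fk)=5g-7=q(\fk)~,\qquad \nu(\fh)=6g-8=q(\fh)~.
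\]
Hence $\nu=q$, by Proposition~\ref{linear}. For admissible $\fw$, this and (\ref{qq}) give
\[
\log_2a(X(\fw))=q(\fw)-7g+9=2+q(X(\fw))~.\qedhere
\]
\end{proof}

\section{Reducible fibers}\label{sec.red}

The case just proved is all that is needed for Corollaries~\ref{symp} and~\ref{bound}(ii), and hence for Stein fillings. For the slope inequality we must also allow separating letters.

Let $P\subset\Sigma$ be a four-holed sphere with boundary curves $\beta_1,\dots,\beta_4$. The lantern relation reads $D(\beta_1\beta_2\beta_3\beta_4)=D(\gamma_1\gamma_2\gamma_3)$, for three suitable curves $\gamma_i$ in $P$. A \emph{lantern substitution} replaces the subword $\beta_1\beta_2\beta_3\beta_4$ of a relator by $\gamma_1\gamma_2\gamma_3$. Endo and Gurtas \cite{EG} showed that its effect on the total space is a rational blowdown along the sphere $S$ of square $-4$ made of $P$ and four thimbles. It lowers $e$ by one and raises $\sigma$ by one, so it raises $q$ by one. If the four critical points are brought into a single fiber, then $S$ is a component of that fiber. Thus $F\cdot S=0$ and $K\cdot S=2$.

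\begin{proof}[Proof of Theorem~\ref{lead} in general]
Let $\fw$ be an admissible relator, and let $\gamma_1$ be a separating letter of $\fw$. On each side of $\gamma_1$ choose a pair of pants bounded by $\gamma_1$ and two non-separating curves. (These two curves are parallel if that side has genus one.) The union is a four-holed sphere. In its lantern relation, all curves other than $\gamma_1$ are homologically non-trivial. By Lemma~\ref{divide} there is a non-separating relator beginning with $\gamma_2\gamma_3$. We insert it directly after $\gamma_1$, and we do the same for every separating letter of $\fw$.

Let $\fr$ be the product of the inserted relators. By (\ref{move}), the relator $\fw\fr$ is equivalent to one obtained from a non-separating relator $\fw'$ by lantern substitutions on disjoint subwords. Hence $X(\fw\fr\fv)$ is obtained from $X(\fw'\fv)$ by rationally blowing down disjoint spheres $S_1,\dots,S_r$ in turn.

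Every fibration in this sequence is admissible by Lemma~\ref{big}. Moreover, the complement of the next sphere is simply connected. Indeed, the part of the fibration lying outside the disk where the substitution takes place is simply connected, as its word contains $\fv$. The complement of the sphere is obtained from this part by attaching $(\Sigma\setminus P)\times D^2$ along $(\Sigma\setminus P)\times S^1$, which adds no generators.

By Section~\ref{sec.proof}, the theorem holds for $X(\fw'\fv)$. By Lemma~\ref{line}, its leading class has value $2$ on every $S_i$. It follows from (D4) that each blowdown leaves exactly one leading class, doubles its coefficient, and preserves its values on the remaining spheres. As each blowdown also raises $q$ by one, the theorem holds for $X(\fw\fr\fv)$.

The theorem holds for $X(\fr\fv)$ as well, since $\fr\fv$ is non-separating. Lemma~\ref{sum}(i) now shows that $\fw$ is monic, and that
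\[
\log_2a(X(\fw))=q(\fw\fr\fv)-q(\fr\fv)-(7g-9)=2+q(X(\fw))~.\qedhere
\]
\end{proof}

\section{Application to Lefschetz fibrations}\label{sec.lf}

\begin{thm}\label{slope}
Let $f:X\to S^2$ be a relatively minimal Lefschetz fibration of genus $g\geq2$ with $e>0$ critical points. Then
\[
7e+11\sigma(X)>0~.
\]
Equivalently, $K_f^2>\chi_f$. In particular, the slope of $f$ is greater than one.
\end{thm}

\begin{proof}
For $g=2$, Matsumoto's signature formula \cite{Ma} gives $\sigma(X)\geq-3e/5$, which suffices. Let $g\geq3$, and let $\fw$ be any relator. For all $k\geq1$, the relator $\fw^k\fv$ is admissible. By Corollary~\ref{bound}(i) and (\ref{qq}),
\[
k\,q(\fw)+q(\fv)-7(g-1)\geq-B(2g-1)~.
\]
Letting $k\to\infty$, we see that $q(\fw)\geq0$.

Now let $\fw$ be a relator for $f$. It has a non-separating letter \cite{Sm1}. Since $g\geq3$, there is a lantern relation in which all seven curves are non-separating. Take a product of three conjugates of $\fw$ which contain $\gamma_1$, $\gamma_2$ and $\gamma_3$ respectively. Hurwitz moves bring these three letters, unchanged, to the front. Reversing the lantern substitution gives a relator with $q=3q(\fw)-1$. This number is non-negative, so $q(\fw)>0$.

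Finally, $q(\fw)=K_f^2-\chi_f$, and $\chi_f>0$ because $\sigma(X)>-7e/11$.
\end{proof}

\begin{rem}
Since $e=12\chi_f-K_f^2$, the theorem bounds the number of singular fibers in terms of $g$ and $c_1^2(X)$:
\[
e<11K_f^2=11\bigl(c_1^2(X)+8g-8\bigr)~.
\]
\end{rem}

\section{Application to Stein fillings}\label{sec.stein}

Contact $3$-manifolds are closed, connected and cooriented.

\begin{thm}\label{stein}
For every contact $3$-manifold $(Y,\xi)$ there is a constant $C$ such that every Stein filling $V$ of $(Y,\xi)$ satisfies
\[
7\chi(V)+11\sigma(V)\geq-C~.
\]
\end{thm}

\begin{proof}
We may assume that a filling exists. Let $N$ be the nucleus of the K3 surface, obtained from $B^4$ by attaching $2$-handles along a $0$-framed right-handed trefoil and a $(-2)$-framed meridian. It is a Stein domain \cite{Go1}. It contains a torus of square $0$ and a sphere of square $-2$ which meet once, and hence a surface of genus $2$ and square $2$. For each filling $V$, the boundary connected sum $V'=V\natural N$ is a Stein filling of the fixed contact manifold $Y'=Y\#\partial N$.

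By \cite{EMM}, the fillable manifold $Y'$ has a simply connected concave symplectic filling $(Q,\omega_Q)$. Let $\lambda_Q$ be the Liouville form near its boundary. We add to $\omega_Q$ a small closed form supported in the interior, so that the relative class $[\omega_Q,\lambda_Q]\in H^2(Q,\partial Q;\BR)$ becomes rational. After rescaling, this class is dual to some $h\in H_2(Q;\BZ)$. Let $n$ be the value on $h$ of the canonical class of $Q$. None of these choices involves $V$.

Given $V$, multiply the Liouville form of $V'$ by a small constant, and attach a piece of the symplectization so that the induced contact form becomes $\lambda_Q|_{Y'}$. Gluing gives a closed symplectic manifold $(X,\omega)$ with $X=V'\cup Q$. Since $\lambda_Q$ extends to a primitive of $\omega$ on all of $V'$, we have $[\omega]=h$. Moreover $K\cdot h=n$.

The map $\pi_1(Y')\to\pi_1(V')$ is onto, because $V'$ has only handles of index at most two. Thus $X$ is simply connected. The class $h$ and the genus $2$ surface in $N$ are orthogonal and have positive squares. So the odd number $b^+(X)$ is at least three, and $X$ is standard by (D2). Corollary~\ref{bound}(ii) gives $q(X)\geq-B(n+1)$. By additivity of $\chi$ and $\sigma$, the difference $q(X)-q(V)$ does not depend on $V$.
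\end{proof}

\begin{cor}\label{finite}
Fix $(Y,\xi)$ and a number $R$. The Stein fillings of $(Y,\xi)$ with $2\chi+3\sigma\le R$ have uniformly bounded Betti numbers. In particular, the Stein fillings with torsion first Chern class realize only finitely many pairs $(\chi,\sigma)$.
\end{cor}

\begin{proof}
We have
\[
\chi=11(2\chi+3\sigma)-3(7\chi+11\sigma)\le11R+3C~.
\]
A Stein filling has $b_1\le b_1(Y)$ and $b_3=0$, so $b_2$ is bounded too. If $c_1(V)$ is torsion, then $-2\chi(V)-3\sigma(V)$ is Gompf's invariant $\theta(\xi)$ \cite{Go1}, and so does not depend on $V$.
\end{proof}

\begin{rem}
The proof of Theorem~\ref{stein} applies without change to all exact fillings $V$ for which $\pi_1(Y)\to\pi_1(V)$ is onto.
\end{rem}

\section{The one-holed torus and extremal fillings}\label{sec.sharp}

\begin{thm}\label{sharp}
There is a contact $3$-manifold which has Stein fillings $V_k$, for all $k\geq1$, with
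\[
\chi(V_k)=11k-1~,\qquad |\sigma(V_k)+7k|\le4~.
\]
\end{thm}

Let $\cT$ be a one-holed torus. Let $m$ and $\ell$ be curves on $\cT$ which meet once, and let $\delta$ be parallel to the boundary. The relator of \cite{GM} mentioned in the introduction expresses the identity $D((m\ell)^6)=D(\delta)$. Put $\fu=\ell(m\ell)^5$, a word of length eleven. As $D(\delta)$ is central,
\begin{equation}\label{mono}
D(\fu^k)=D(\delta)^kD(m)^{-k}~.
\end{equation}
We want to cancel the two factors on the right against each other. Baykur and Van Horn-Morris \cite{BV} cancel opposite powers of conjugate multitwists by writing their product as a commutator. This is not available here, since $\delta$ separates and $m$ does not. Instead we realize both curves as Legendrian knots and join them by a round handle.

We use two standard facts from contact topology. First, two pages cut an open book into two handlebodies, its \emph{halves}. By Torisu's theorem \cite{To}, the supported contact structure is characterized up to isotopy by the following properties: the common boundary of the halves is convex with the binding as dividing set, and both halves are tight.

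Second, let $\Lambda_1\cup\Lambda_2$ be an oriented Legendrian link, with meridians $\mu_i$ and contact longitudes $\lambda_i$. Remove standard neighborhoods of both components. \emph{Round surgery} glues the two resulting convex tori to each other, matching dividing sets and coorientations, by the map
\begin{equation}\label{glue}
\lambda_1\mapsto\lambda_2~,\qquad \mu_1\mapsto-\mu_2~.
\end{equation}
It is realized by a Weinstein cobordism with one $1$-handle and one $2$-handle. See \cite{Ad}, or \cite{Av}, where it is the Liouville connect sum along the ribbons of the two knots.

Let $Y_k$ be the contact manifold supported by the open book with page $\cT$ and monodromy (\ref{mono}). Thus $Y_0$ is the Stein fillable manifold $\partial(\cT\times D^2)$.

\begin{lem}\label{leg}
There is a Legendrian link $\Lambda_1\cup\Lambda_2$ in $Y_0$ such that, for every $k\geq1$, contact $(-1/k)$-surgery on $\Lambda_1$ together with contact $(1/k)$-surgery on $\Lambda_2$ yields $Y_k$.
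\end{lem}

\begin{proof}
Let $H_1$ and $H_2$ be the halves of $Y_0$. Let $\Lambda_2$ be a Legendrian realization of $m$ on a page inside $H_2$.

To construct $\Lambda_1$, take a convex copy $S$ of $\partial H_1$ inside $H_1$. Its dividing curve cuts it into two copies of $\cT$. Legendrian realize $m$ in one of them and fold $S$ along it \cite[Section 5.3]{Ho}. This is an isotopy of $S$ inside $H_1$, after which $S$ is convex with two additional dividing curves parallel to $m$. The curve $\delta$ in the same copy of $\cT$ is disjoint from the dividing set, and now has dividing curves on both sides. By the Legendrian realization principle \cite{Ho}, it can be made Legendrian, with contact framing equal to the framing given by $S$. This is $\Lambda_1$. As a framed knot in $H_1$, it is smoothly isotopic to $\delta$ on a page with the page framing.

Smoothly, the two surgeries therefore produce the open book with monodromy (\ref{mono}), and the surgered manifolds $H_1'$ and $H_2'$ are its halves. Their common boundary and its dividing set are unchanged. Contact $(-1/k)$-surgery is Legendrian surgery on $k$ push-offs \cite{DG}. So $H_1'$ lies in the Stein fillable manifold obtained from $Y_0$ by the first surgery alone, and it is tight. The second surgery is the usual operation of cutting $H_2$ along a page and regluing by $D(m)^{-k}$. So $H_2'$ is a half of a supporting open book, and it is tight as well. Torisu's theorem identifies the result with $Y_k$.
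\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $Y$ be the result of round surgery on $\Lambda_1\cup\Lambda_2\subset Y_0$. By Lemma~\ref{leg}, $Y_k$ is obtained from the exterior of this link by gluing in two tight solid tori, with meridians
\[
\mu_1'=\mu_1-k\lambda_1~,\qquad \mu_2'=\mu_2+k\lambda_2~.
\]
Their dividing curves are parallel to $\lambda_1$ and $\lambda_2$, which are longitudes of the new solid tori. Hence these solid tori are standard neighborhoods of a Legendrian link in $Y_k$ \cite{Ho}. The map (\ref{glue}) sends $\lambda_1$ to $\lambda_2$ and $\mu_1'$ to $-\mu_2'$. Round surgery on the new link therefore glues the same contact exterior by the same map, and its result is again $Y$.

Let $U_k$ be the Lefschetz fibration over the disk with fiber $\cT$ and word $\fu^k$. Its vanishing cycles are non-separating, so it is a Stein filling of $Y_k$ \cite{AO,Pl}. Let $V_k$ be the union of $U_k$ and the round surgery cobordism from $Y_k$ to $Y$. By Eliashberg's theorem \cite{El,Go1}, this is a Stein filling of $Y$. We have
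\[
\chi(V_k)=\chi(U_k)=11k-1~,\qquad |\sigma(V_k)-\sigma(U_k)|\le1~.
\]

It remains to estimate $\sigma(U_k)$. Since $D(\fu)$ fixes $m$, formula (\ref{move}) gives $(m\ell)^{6k}=(m\fu)^k\sim m^k\fu^k$. The fibration over the disk with word $(m\ell)^{6k}$ is the complement in $E(k)$ of a neighborhood of a fiber and a section. It has signature $-8k$. The fibration with word $m^k$ has signature $-(k-1)$, as its second homology is spanned by a chain of $k-1$ spheres of square $-2$. The first fibration is obtained by gluing the second to $U_k$ along $\cT\times I$. By Wall's theorem \cite{Wa}, the signatures add up to within a Maslov index of three lagrangians in $H_1(\partial(\cT\times I);\BQ)\cong\BQ^4$. Such an index has absolute value at most $2$. Hence $|\sigma(U_k)+7k+1|\le2$, and the theorem follows.
\end{proof}

\begin{cor}
Let $s$ be a real number. Then $\sigma+s\chi$ is bounded below on the Stein fillings of each contact $3$-manifold if and only if $s\geq7/11$.
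\end{cor}

\begin{proof}
Every Stein filling of $(Y,\xi)$ has $\chi\geq1-b_1(Y)$. So Theorem~\ref{stein} gives a lower bound whenever $s\geq7/11$. If $s<7/11$, then $\sigma(V_k)+s\chi(V_k)\to-\infty$ for the fillings of Theorem~\ref{sharp}.
\end{proof}

\end{document}
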